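\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A set of integers which is $\Lambda(p)$ for every $p<2$ but not $\Lambda(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rudin asked in 1960 whether the classes of $\Lambda(p)$ sets are distinct for different values of $p$, and Bourgain showed that they are when $p>2$. We study what happens as $p$ approaches $2$ from below. We construct a set of positive integers which is $\Lambda(p)$ for every $p<2$ but is not $\Lambda(2)$. In particular, there is no $p<2$ for which $\Lambda(p)$ implies $\Lambda(2)$. The construction starts from a Riesz product with random phases, which we use to sub-sample frequencies on a hierarchy of scales. We then intersect a power of the resulting set with a random subgroup. To analyze this intersection, we prove a Brascamp--Lieb inequality for densities of bounded size on vector spaces over finite fields.\\\\
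\textbf{Keywords}: $\Lambda(p)$ sets, Riesz products, random sub-sampling, entropy inequalities\\
\textbf{Mathematics Subject Classification}: 43A46, 42A55, 46B09, 11B30
\end{abstract}

\section{Introduction}
A basic question in harmonic analysis is how much the spectrum of a function says about its integrability. Suppose that every integrable function with frequencies in a set $E$ automatically lies in $L_p$ for all $p<2$. Must every such function be square integrable?

Let us make this precise. We give each compact abelian group $G$ its Haar probability measure. For $E\subset\widehat G$, we write $\mathcal T_E$ for the trigonometric polynomials with spectrum in $E$, and set
\begin{equation}
\kappa_p(E):=\sup\{\|f\|_p:~f\in\mathcal T_E,~\|f\|_1\leq 1\}.
\end{equation}
Following Rudin \cite{rudin}, for $p>1$ we call $E$ a $\Lambda(p)$ set if $\kappa_p(E)<\infty$. By H\"older's inequality, $L_1$ may be replaced here by any $L_q$ with $0<q<p$, and this extends the definition to all $p>0$. The condition becomes stronger as $p$ grows, and Rudin asked whether it becomes strictly stronger.

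For $p>2$, Bourgain \cite{bourgain} constructed $\Lambda(p)$ subsets of $\Z$ which are not $\Lambda(q)$ for any $q>p$ (see \cite{bik1} for a recent proof and \cite{blei} for history). Below $2$ the situation is different. Using work of Rosenthal \cite{rosenthal}, Bachelis and Ebenstein \cite{be} proved that for $1\leq p<2$ every $\Lambda(p)$ set is $\Lambda(p+\epsilon)$ for some $\epsilon>0$, and Hare \cite{hare} extended this to $p<1$. These results leave open whether the self-improvement continues all the way to $2$.

The standard constructions do not decide this. Bourgain's sets fail to be $\Lambda(q)$ because they exceed the bound $CN^{2/q}$ on the number of elements in an interval of length $N$, and this bound says nothing at $q=2$. On suitable sets containing a fixed proportion of $N$ characters, the $L_1$ and $L_2$ norms are comparable up to a power of $\log N$ \cite{talagrand,gmpt,bik2}. Some loss is unavoidable, since dense sets contain large parallelepipeds, which carry Riesz products \cite{fp,gmpt,siegel}. However, parallelepipeds destroy the $\Lambda(p)$ property for $p<2$ as well.

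Our main result is that the self-improvement can stop exactly at $2$.

\begin{theorem}\label{main}
There is a set $E$ of positive integers such that $\kappa_p(E)<\infty$ for every $p<2$, but $\kappa_2(E)=\infty$.
\end{theorem}

Thus a single set separates $\Lambda(2)$ from all of the classes $\Lambda(p)$ with $p<2$. Equivalently, $L_1(\T)$ has a closed translation invariant subspace which is contained in $L_p$ for every $p<2$, but not in $L_2$.

Let us describe the construction. We start from two ideas in Siegel's work on Fourier sampling numbers \cite{siegel}. The first is to insert independent random phases into a Riesz product, so that averages of $\prod_i(1+z_i\chi_i)$ factor regardless of the relations between the characters $\chi_i$. The second is to sub-sample frequencies on a hierarchy of scales with a summable budget. We combine them by viewing the Riesz product as a function of the frequency, with one layer of factors for each scale. The frequencies which carry its mass form a locally very sparse set. A random subset $B$ of them has bounded $\kappa_2(B)$, and yet it is the spectrum of a function with a fixed fraction of its $L_2$ mass on a tiny set.

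The $k$-fold tensor power of this function has nearly all of its $L_2$ mass on a tiny set. The product $B^k$ contains large parallelepipeds, so we intersect it with a coset of a random subgroup. (A random restriction of a tensor power was used in a similar spirit by Alon and Szegedy \cite{as}.) The main difficulty is to bound $\kappa_p$ for the intersection independently of $k$. For this we use the following inequality. A \emph{density} is a function $\rho\geq0$ with integral $1$, and $\Ent(\rho):=\int\rho\log\rho$.

\begin{theorem}\label{entropy}
Let $P$ be a prime, $1\leq r<k$ integers, $q>1$, $M\geq1$ and $\epsilon>0$. Then there is an integer $D\geq 1$ with the following property. Let $V_1,\dots,V_k$ be subspaces of a finite vector space $G$ over $\F_P$ such that
\begin{equation}\label{design}
\sum_{j=1}^k\dim(W\cap V_j^\perp)\leq r\dim W\quad\text{for every subspace $W\subset\widehat G$ with $\dim W\leq D$},
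\end{equation}
and let $A_j$ denote averaging over the cosets of $V_j$. Then every density $\rho$ on $G$ with $\|\rho\|_q\leq M$ satisfies
\begin{equation}
\sum_{j=1}^k\Ent(A_j\rho)\leq r\Ent(\rho)+\epsilon.
\end{equation}
\end{theorem}

If \eqref{design} is assumed for all $W$, this is the known Brascamp--Lieb inequality for finite groups \cite{christ}. That assumption fails in our application, and the point is that $D$ does not depend on $\dim G$. Condition \eqref{design} is the subspace design condition of coding theory \cite{gk}, which was linked to Brascamp--Lieb inequalities on low-dimensional subspaces in \cite{bcdz}.

In Section \ref{upper} we construct finite sets $E_k$ and bound $\kappa_p(E_k)$ from above. In Section \ref{lower} we bound $\kappa_2(E_k)$ from below and deduce Theorem \ref{main}. Theorem \ref{entropy} is proved in Section \ref{entropy-section}, and the set $B$ is constructed in Section \ref{base-section}. Section \ref{conclusion} lists some remaining questions.

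\section{Upper bounds}\label{upper}
Throughout, $C$ denotes an absolute constant whose value may change, $\theta:=2^{-11}$, and norms of Fourier coefficients are taken with respect to counting measure. Our building block is the following result, whose proof we postpone to Section \ref{base-section}.

\begin{proposition}\label{base}
There is an absolute constant $C_0$ with the following property. For every abelian group $\Sigma$ of sufficiently large finite order $N$, there are a set $B\subset\widehat\Sigma$, a function $g\in\mathcal T_B$ and a set $U\subset\Sigma$ such that
\begin{equation}
\kappa_2(B)\leq C_0,\qquad \|g\|_2=1,\qquad |U|\leq\sqrt N,\qquad \int_U|g|^2\geq\theta.
\end{equation}
\end{proposition}

\subsection{The sets $E_k$}
Let $\mathcal L_P:=\|1+z+\cdots+z^{P-1}\|_{L_1(\T)}=O(\log P)$, and fix a prime $P$ so large that
\begin{equation}\label{choice-P}
4\mathcal L_P<P^{\theta/16}.
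\end{equation}
Let $k$ be a multiple of $16/\theta$, and put $a=\theta k/8$ and $r=k-a/2$. Let $D$ be given by Theorem \ref{entropy} for $q=2/(2-1/k)$, $M=C_0^{2k}$ and $\epsilon=1$. Finally, let $s$ be sufficiently large in terms of $k$, and set $\Sigma=\F_P^s$, $N=P^s$ and $n=ks$. We take $B$, $g$ and $U$ from Proposition \ref{base}, and we choose two subgroups.

First, there is a subspace $L\subset\widehat\Sigma^k$ of codimension at most $as$ such that
\begin{equation}\label{code}
\sum_{j=1}^k\dim\pi_j(W)\geq\frac a2\dim W\quad\text{for every subspace $W\subset L$ with $\dim W\leq D$},
\end{equation}
where $\pi_j$ is the $j$-th coordinate projection. Indeed, let $L$ be the kernel of a uniformly random linear map to $\F_P^{as}$. There are at most $P^{(s+u)t}$ matrices of size $s\times u$ and rank $t$. So for $1\leq u\leq D$, at most $C(k,D)P^{sau/2}$ subspaces of $\widehat\Sigma^k$ of dimension $u$ violate the inequality in \eqref{code}. Each lies in $L$ with probability $P^{-sau}$, and a union bound applies when $s$ is large.

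Second, there is a subgroup $L'\subset\Z^n$ of prime index $R\neq P$, with $R\leq2\cdot16^n$, such that
\begin{equation}\label{lattice}
|w|_1\geq2n\quad\text{for all non-zero $w\in L'$}.
\end{equation}
Indeed, at most $2^n\binom{3n}{n}\leq16^n$ vectors have $|w|_1<2n$. We take a prime $R\in(16^n,2\cdot16^n)$ and the kernel of a random homomorphism $\Z^n\to\Z/R\Z$, and apply a union bound again.

We identify $\Sigma^k$ with $\Omega:=\{z\in\T^n:z_i^P=1\text{ for all }i\}$, and we view $B^k$ as a subset of $\{0,\dots,P-1\}^n\subset\Z^n$. Set
\begin{equation}
\Gamma:=\Big\{w\in L':~w\bmod P\in L,~\sum_iw_i\equiv0\pmod{Pn}\Big\}.
\end{equation}
The set $E_k$ will be the intersection of $B^k$ with a coset of $\Gamma$, to be chosen in Section \ref{lower}. Note that the elements of $\mathcal T_{E_k}$ are homogeneous polynomials of a common degree less than $Pn$. We will prove that, for every choice of the coset,
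\begin{equation}\label{upper-bound}
\kappa_p(E_k)\leq e^{C/(2-p)}\quad\text{for $1<p<2$}.
\end{equation}

\subsection{The bound on the finite group}
Let $f\neq0$ be a function on $\Sigma^k$ whose spectrum lies both in $B^k$ and in a coset of $L$. We claim that
\begin{equation}\label{finite-bound}
\|f\|_p\leq e^{C/(2-p)}\|f\|_1.
\end{equation}
Applying $\kappa_2(B)\leq C_0$ in one variable at a time, together with Minkowski's inequality, gives $\|f\|_2\leq C_0^k\|f\|_1$. This proves \eqref{finite-bound} when $p>2-1/k$.

Suppose that $p\leq2-1/k$, and put $\rho=|f|^p/\|f\|_p^p$. Then $\|\rho\|_q\leq\|\rho\|_{2/p}\leq M$, and $\rho$ is invariant under $L^\perp$. We regard $\rho$ as a density on $G=\Sigma^k/L^\perp$, whose dual is $L$, and let $V_j$ be the image of the $j$-th factor of $\Sigma^k$. Then $A_j$ averages the $j$-th variable, and \eqref{code} is exactly \eqref{design}. Theorem \ref{entropy} yields
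\begin{equation}\label{lines}
\frac{\theta k}{16}\Ent(\rho)\leq1+\sum_{j=1}^k\big(\Ent(\rho)-\Ent(A_j\rho)\big).
\end{equation}
The $j$-th summand is a weighted average of the entropies of the densities $\tau=|h|^p/\|h\|_p^p$ on $\Sigma$, where $h\in\mathcal T_B$ is obtained from $f$ by fixing all variables but the $j$-th. By Jensen's inequality,
\begin{equation}
\Ent(\tau)\leq\frac p{2-p}\log\int\tau^{2/p}=\frac{2p}{2-p}\log\frac{\|h\|_2}{\|h\|_p}\leq\frac{4\log C_0}{2-p}.
\end{equation}
Hence \eqref{lines} gives $\Ent(\rho)\leq C/(2-p)$. Using Jensen's inequality once more, we get
\begin{equation}
\frac{\|f\|_1}{\|f\|_p}=\int\rho\cdot\rho^{1/p-1}\geq e^{-(1-1/p)\Ent(\rho)},
\end{equation}
which proves \eqref{finite-bound}.

\subsection{The bound on the torus}
To pass from $\Omega$ to $\T^n$ without a loss depending on $n$, we use a spectral gap argument of the kind introduced by Lata{\l}a and Oleszkiewicz \cite{lo}. For $f\in\mathcal T_{E_k}$ and $z\in\T^n$, let
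\begin{equation}
u(z):=\big(\E_{\omega\in\Omega}|f(z\omega)|^p\big)^{1/p}.
\end{equation}
Then $\|u\|_p=\|f\|_p$. Applying \eqref{finite-bound} to $\omega\mapsto f(z\omega)$ and integrating in $z$ gives $\|u\|_1\leq e^{C/(2-p)}\|f\|_1$.

The function $u$ is invariant under $\Omega$ and under the annihilator of $L'$. Its spectrum therefore lies in $P\Z^n\cap L'=PL'$, whose non-zero elements satisfy $|w|_1\geq2Pn$ by \eqref{lattice}. Let $K\geq0$ be the product Poisson kernel with $\widehat K(w)=e^{-|w|_1/(Pn)}$. Homogeneity gives $K*f=\alpha f$ with $\alpha\geq e^{-1}$, so the triangle inequality gives $e^{-1}u\leq K*u$. Thus
\begin{equation}
e^{-1}\|u\|_2^2\leq\langle K*u,u\rangle\leq\|u\|_1^2+e^{-2}\|u\|_2^2.
\end{equation}
It follows that $\|u\|_p\leq\|u\|_2\leq3\|u\|_1$, and \eqref{upper-bound} is proved.

\section{Lower bounds}\label{lower}
We now show that the coset defining $E_k$ can be chosen so that
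\begin{equation}\label{lower-bound}
\kappa_2(E_k)\geq\sqrt{\theta k}/3.
\end{equation}
Write $g^{\otimes k}=g'+g''$, where $g'$ is the restriction of $g^{\otimes k}$ to the set of points having at least $\theta k/2$ coordinates in $U$. This set has measure at most $2^kN^{-\theta k/4}$. Under the density $|g^{\otimes k}|^2$, the coordinates lie in $U$ independently with probability at least $\theta$. The Cauchy--Schwarz and Chebyshev inequalities therefore give
\begin{equation}
\|g'\|_1\leq2^{k/2}P^{-\theta n/8},\qquad\|g''\|_2\leq2/\sqrt{\theta k}.
\end{equation}
Extend these functions from $\Omega$ to polynomials $h=h'+h''$ on $\T^n$ with spectrum in $\{0,\dots,P-1\}^n$. This extension is an isometry in $L_2$, and testing on point masses shows that its norm in $L_1$ is $\mathcal L_P^n$.

The index $I$ of $\Gamma$ is at most $2Pn\cdot16^nP^{\theta n/8}$. For a polynomial $v$, let $v_1,\dots,v_I$ be its components on the cosets of $\Gamma$, and set
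\begin{equation}
Sv(z):=\Big(\sum_{i=1}^I|v_i(z)|^2\Big)^{1/2}=\Big(\frac1I\sum_{t\in\Gamma^\perp}|v(tz)|^2\Big)^{1/2}.
\end{equation}
Then $\|Sv\|_1\leq\min\{\sqrt I\|v\|_1,\|v\|_2\}$. By Minkowski's inequality,
\begin{equation}
\Big(\sum_i\|h_i\|_1^2\Big)^{1/2}\leq\|Sh'\|_1+\|Sh''\|_1\leq\sqrt{2^{k+1}Pn}\,\big(4\mathcal L_PP^{-\theta/16}\big)^n+\frac2{\sqrt{\theta k}}.
\end{equation}
By \eqref{choice-P}, this is at most $3/\sqrt{\theta k}$ when $s$ is large. Since $\sum_i\|h_i\|_2^2=1$ and $h$ has spectrum in $B^k$, some coset satisfies \eqref{lower-bound}.

It remains to combine the sets $E_k$ into one set of integers. For $1\leq p\leq2$, let $\psi_p(t)=\min\{t^2,t^p\}$. We use the Rosenthal-type inequality of Johnson and Schechtman \cite{js}, which states that independent symmetric random variables $\xi_i$ satisfy
\begin{equation}\label{js}
\Big\|\sum_i\xi_i\Big\|_p\eqsim\inf\Big\{\lambda>0:~\sum_i\E\psi_p(|\xi_i|/\lambda)\leq1\Big\},
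\end{equation}
with constants depending only on $p$.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $1<p<2$, and let $C_p$ denote constants depending only on $p$. By \eqref{lower-bound}, $E_k$ has more than one element, so its degree is positive. Hence each $f\in\mathcal T_{E_k}$ has a symmetric distribution.

Let $\xi_1,\dots,\xi_m$ be independent copies of such an $f$, and set $X=\|\sum_{i\leq m}f(t_i\,\cdot)\|_1$, where the $t_i\in\T^n$ are independent and uniform. Khintchine's inequality gives $\E X=\|\sum\xi_i\|_1\geq C^{-1}\sqrt m\|f\|_1$, and the Efron--Stein inequality gives $\operatorname{Var}X\leq2m\|f\|_1^2$. Applying \eqref{upper-bound} to the sum of translates, we get
\begin{equation}\label{iid}
\Big\|\sum_i\xi_i\Big\|_p\leq C_p(\E X^2)^{1/2}\leq C_p\Big\|\sum_i\xi_i\Big\|_1.
\end{equation}
If $0<\E\psi_1(|f|)\leq1$, we take $m=\lfloor1/\E\psi_1(|f|)\rfloor$ in \eqref{iid} and apply \eqref{js} to both sides. This gives
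\begin{equation}
\E\psi_p(|f|/C_p)\leq1/m\leq2\,\E\psi_1(|f|).
\end{equation}
Summing this over $k$ and using \eqref{js} again, we find that
\begin{equation}\label{independent}
\Big\|\sum_kf_k\Big\|_p\leq C_p\Big\|\sum_kf_k\Big\|_1
\end{equation}
for every finite sum of polynomials $f_k\in\mathcal T_{E_k}$ in disjoint sets of variables.

Now enumerate these blocks of variables, and let $\mathcal X_i$ be the span of the constants and of the first $i$ spaces $\mathcal T_{E_k}$. We substitute a positive power of $e^{ix}$ for each variable, one block at a time. We claim that this can be done so that, on $\mathcal X_i$, every $L_p$-norm with $1\leq p\leq2$ changes by a factor of at most $\prod_{l\leq i}(1+2^{-l})$.

Indeed, since $\mathcal X_{i-1}$ contains the constants, Fubini's theorem and the inductive hypothesis let us substitute in the first $i-1$ blocks. This leaves a finite-dimensional space of polynomials $v$ on $\T\times\T^n$. The curves $(e^{ix},e^{iTx},\dots,e^{iT^nx})$ equidistribute as the integer $T$ tends to infinity, uniformly on the compact family $\{|v|^p:\|v\|_2=1,~1\leq p\leq2\}$. A large $T$ completes the inductive step.

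Let $E$ be the resulting set of frequencies. By \eqref{independent}, $\kappa_p(E)<\infty$ for all $p<2$, and by \eqref{lower-bound}, $\kappa_2(E)=\infty$.
\end{proof}

\section{The entropy inequality}\label{entropy-section}
In this section we prove Theorem \ref{entropy}. Write
\begin{equation}
J(\rho):=\sum_{j=1}^k\Ent(A_j\rho)-r\Ent(\rho).
\end{equation}
On densities which are bounded in $L_q$, the functional $J$ is uniformly continuous in $L_1$, with a modulus independent of $G$. After truncating $\rho$, mixing it with a constant and enlarging $M$, we may therefore assume that $1/M\leq\rho\leq M$. We call such densities \emph{$M$-bounded}. Note also that \eqref{design} with $\dim W=1$ says that any $r+1$ of the $V_j$ span $G$.

We use a doubling operation familiar from Ball's inequality (see \cite{bcct}) and from \cite{ggmt}. Define the densities
\begin{equation}
\rho^\circ(h):=\int\rho(x)\rho(x+h)\,dx,\qquad\rho_h(x):=\frac{\rho(x)\rho(x+h)}{\rho^\circ(h)}.
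\end{equation}
The chain rule for the relative entropy $\KL(\rho\|\sigma)=\int\rho\log(\rho/\sigma)$ gives
\begin{equation}\label{chain}
2\KL(\rho\|\sigma)=\KL(\rho^\circ\|\sigma^\circ)+\E_{h\sim\rho^\circ}\KL(\rho_h\|\sigma_h).
\end{equation}
Now $\Ent(\rho)-\Ent(A_j\rho)$ is the minimum of $\KL(\rho\|\sigma)$ over $V_j$-invariant densities $\sigma$, and this invariance passes to $\sigma^\circ$ and $\sigma_h$. Applying \eqref{chain} with $\sigma=1$ and with $\sigma=A_j\rho$, we obtain
\begin{equation}\label{doubling}
2J(\rho)\leq J(\rho^\circ)+\E_{h\sim\rho^\circ}J(\rho_h).
\end{equation}

Define random densities by $\rho^{(0)}=\rho$ and $\rho^{(m)}=(\rho^{(m-1)})_{h_m}$, where $h_m$ is drawn from $(\rho^{(m-1)})^\circ$. Then $\rho^{(m)}$ is a normalized product of $2^m$ translates of $\rho$, so it is $M_m$-bounded with $M_m=M^{2^{m+1}}$. By \eqref{chain}, the numbers
\begin{equation}
e_m(\rho):=2^{-m}\E\Ent(\rho^{(m)})\in[0,\log M]
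\end{equation}
are non-increasing in $m$. The theorem follows from two lemmas.

\begin{lemma}\label{linear}
If $D$ is sufficiently large in terms of $k$, $M$ and $\epsilon$, then $J(\rho^\circ)\leq\epsilon$ for every $M$-bounded density $\rho$.
\end{lemma}

\begin{lemma}\label{nonlinear}
There is an $m=m(P,k,M,\epsilon)$ with the following property. If any $r+1$ of the $V_j$ span $G$, then every $M$-bounded density satisfies $J(\rho)\leq k(e_0(\rho)-e_m(\rho))+\epsilon$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{entropy}]
Put $m_0=0$ and $m_{i+1}=m_i+m(P,k,M_{m_i},\epsilon)$. By the pigeonhole principle, some $i\leq k\epsilon^{-1}\log M$ satisfies $k(e_{m_i}(\rho)-e_{m_{i+1}}(\rho))\leq\epsilon$. Since $m_i$ is bounded in terms of $P,k,M$ and $\epsilon$, we can fix $D$ in advance so that Lemma \ref{linear} applies to $\rho^{(0)},\dots,\rho^{(m_i)}$. Iterating \eqref{doubling} and then applying Lemma \ref{nonlinear} to $\rho^{(m_i)}$ gives
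\begin{equation}
J(\rho)\leq\epsilon+2^{-m_i}\E J(\rho^{(m_i)})\leq2\epsilon+k\big(e_{m_i}(\rho)-e_{m_{i+1}}(\rho)\big)\leq3\epsilon.
\end{equation}
Replacing $\epsilon$ by $\epsilon/3$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
Let $\dim W\leq D$, and let $\sigma$ maximize $J$ among all densities with spectrum in $W$. By \eqref{doubling}, $\sigma^\circ$ is also a maximizer. Since $\widehat{\sigma^\circ}=|\widehat\sigma|^2$, iterating and passing to the limit gives a maximizer whose Fourier transform is the indicator of a subspace $W'\subset W$. Its value is $(\sum_j\dim(W'\cap V_j^\perp)-r\dim W')\log P\leq0$. Hence $J\leq0$ on all densities with spectrum in $W$.

Now let $W$ be spanned by $\{w:|\widehat\rho(w)|\geq\eta\}$, so that $\dim W\leq M/\eta^2$. The average of $\rho^\circ$ over the cosets of $W^\perp$ is a density with spectrum in $W$, and it lies within $\eta\sqrt M$ of $\rho^\circ$ in $L_2$. The lemma follows from uniform continuity when $\eta$ is small and $D\geq M/\eta^2$.
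\end{proof}

For Lemma \ref{nonlinear} we need the inverse theorem for the Gowers norms. A map between abelian groups is a \emph{polynomial of degree at most $d$} if all of its $(d+1)$-fold differences vanish.

\begin{theorem}[Tao and Ziegler \cite{tz}]\label{inverse}
For every $d\geq0$ and $\eta>0$ there is a $c=c(P,d,\eta)>0$ such that the following holds on every finite vector space $G$ over $\F_P$. If $|\psi|\leq1$ and $\|\psi\|_{U^{d+1}}\geq\eta$, then $|\int\psi e^{-2\pi iQ}|\geq c$ for some polynomial $Q:G\to\mathbb R/\Z$ of degree at most $d$.
\end{theorem}

We also need the following fact about such polynomials:
\begin{equation}\label{atoms}
\text{a non-empty common level set of $u$ polynomials of degree $\leq d$ has measure $\geq2^{-udP^d}$.}
\end{equation}
Indeed, $Q-Q(0)$ takes values in the cyclic group of order $P^d$ \cite{tz}. Every map from this group to $\F_P$ has degree less than $P^d$, and the degree of a composition is at most the product of the degrees \cite{am}. So the indicator of the common level set is a non-zero polynomial $G\to\F_P$ of degree at most $udP^d$. Finally, a non-zero polynomial of degree at most $t$ has support of measure at least $2^{-t}$. This follows by induction on $t$, since taking a difference at most doubles the size of the support.

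\begin{proof}[Proof of Lemma \ref{nonlinear}]
We rewrite $\prod_jA_j\rho$ as a product of $k$ densities, all but $r$ of which are close to functions of polynomials. This step is inspired by the concatenation theorems of \cite{tz2}, although we do not use them.

Start with $\sigma_1=\cdots=\sigma_k=1$, and keep $\sigma_0=\rho$ fixed. For $j=1,\dots,k$ in turn, make the simultaneous replacements
\begin{equation}\label{sort}
\sigma_t\longleftarrow\frac{\sigma_t}{A_j\sigma_t}\,A_j\sigma_{t-1},\qquad1\leq t\leq k.
\end{equation}
Each $\sigma_t$ remains a density, bounded above and below in terms of $k$ and $M$. Before step $j$ we have $\sigma_t=1$ for $t\geq j$, so this step multiplies $\sigma_1\cdots\sigma_k$ by $A_j\rho$. At the end, $\sigma_1\cdots\sigma_k=\prod_jA_j\rho$. Since $\Ent(A_j\rho)=\int\rho\log A_j\rho$ and $\int\rho\log\sigma_t\leq\Ent(\rho)$, we get
\begin{equation}\label{sorted}
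J(\rho)\leq\sum_{t=r+1}^k\int\rho\log\sigma_t.
\end{equation}

Next, we describe the structure of the $\sigma_t$. A \emph{pattern of length $d$} is a function
\begin{equation}
x\mapsto\E_{h\in H}\prod_{i=1}^dg_i(x+h_i),
\end{equation}
where $|g_i|\leq1$ and $H$ is a subspace of $G^d$. It has \emph{type $(j,t)$} if each of the $d$ coordinate projections of $H$ contains at least $t$ of the spaces $V_1,\dots,V_j$. The constant $1$ has every type, and $\rho/M$ has type $(j,0)$ for every $j$. A product of two patterns of type $(j,t)$ has the same type, as we see by taking the direct product of their subspaces. The operator $A_j$ turns type $(j-1,t)$ into type $(j,t+1)$, since it adds the diagonal copy of $V_j$ to $H$.

We approximate the reciprocals in \eqref{sort} by polynomials in one real variable and argue by induction on $j$. This shows that after step $j$, the density $\sigma_t$ can be approximated uniformly, to any accuracy $\epsilon'$, by a linear combination of patterns of type $(j,t)$. The lengths of the patterns and the sum of the absolute values of the coefficients are bounded by an integer $d=d(k,M,\epsilon')$.

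For a pattern $F$ of type $(k,t)$ with $t>r$, all coordinate projections of $H$ are onto $G$. Choose linear maps $\iota_i:G\to H$ with $(\iota_iy)_i=y$. In the average $\int\psi F$, substitute $x+\sum_iy_i$ for $x$ and $h-\sum_i\iota_iy_i$ for $h$, and average over the $y_i\in G$. The factor $g_i$ then does not depend on $y_i$. One application of the Cauchy--Schwarz inequality in each $y_i$, together with the monotonicity of the Gowers norms, gives
\begin{equation}\label{gvn}
\Big|\int\psi F\Big|\leq\|\psi\|_{U^{d+1}}.
\end{equation}

Fix $t>r$ and $\eta>0$. There are polynomials $Q_1,\dots,Q_u$ of degree at most $d$, with $u$ bounded in terms of $P,k,M,d$ and $\eta$, such that $\sigma:=\E[\sigma_t\mid Q_1,\dots,Q_u]$ satisfies $\|\sigma_t-\sigma\|_{U^{d+1}}\leq\eta$. Indeed, as long as this fails, Theorem \ref{inverse} supplies another polynomial which increases $\|\sigma\|_2^2$ by a fixed amount. By \eqref{gvn},
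\begin{equation}
\|\sigma_t-\sigma\|_2^2=\int(\sigma_t-\sigma)\sigma_t\leq2\epsilon'+d\eta.
\end{equation}
The density $\sigma$ obeys the same upper and lower bounds as $\sigma_t$. Choosing first $\epsilon'$ and then $\eta$ small, we obtain
\begin{equation}\label{replace}
\int\rho\log\sigma_t\leq\int\rho\log\sigma+\frac\epsilon{2k}.
\end{equation}

Finally, define $\sigma^{(m)}$ from $\sigma$ using the same shifts $h_1,\dots,h_m$ as for $\rho^{(m)}$. It is a function of the iterated differences of the $Q_i$ along subsets of these shifts of size at most $d$. There are at most $u(m+1)^d$ such differences. Since $\sigma^{(m)}$ is a density, \eqref{atoms} gives $\log\sigma^{(m)}\leq udP^d(m+1)^d$. Iterating \eqref{chain}, we find
\begin{equation}
e_0(\rho)-\int\rho\log\sigma=\KL(\rho\|\sigma)\geq2^{-m}\E\KL(\rho^{(m)}\|\sigma^{(m)})\geq e_m(\rho)-2^{-m}udP^d(m+1)^d.
\end{equation}
We choose $m$ so that the last term is at most $\epsilon/(2k)$ in size. Combining this with \eqref{sorted} and \eqref{replace} proves the lemma.
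\end{proof}

\section{Sub-sampling by Riesz products}\label{base-section}
In this section we prove Proposition \ref{base}. Write $\Pi_F$ for the Fourier projection onto $F\subset\widehat\Sigma$, and set $\delta=2^{-9}$. We call $F$ \emph{$\ell$-sparse} if it contains no sumset $X+Y$ with $|X|=|Y|=\ell$.

Given $\ell$, put $\eta=1/(8\ell+8)$. For $\lambda\geq1$ let $Q=\lceil\lambda^{2-\eta}\rceil$. Let $\mathcal P_\lambda$ be the family of products $Y_1Y_2\overline{Y_3}$, where each $Y_i$ is an average of $Q$ functions of the form $0$ or $2\lambda\zeta\gamma$, with $\gamma\in\widehat\Sigma$ and $\zeta\in\{\pm1,\pm i\}$. This family has at most $(5N)^{3Q}$ members, and each has at most $Q^3$ frequencies.

The first lemma provides the set $B$.

\begin{lemma}\label{random-set}
There are absolute constants $\ell$ and $\lambda_0$ such that, for large $N$, there are sets $B\subset F\subset\widehat\Sigma$ with the following properties.
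\begin{enumerate}
\item $F$ is $\ell$-sparse.
\item If $\lambda\geq\lambda_0$ is a power of $2$, $\Phi\in\mathcal P_\lambda$ and $t>0$, then $T_t:=\{\gamma\in F:|\widehat\Phi(\gamma)|>t\}$ satisfies
\begin{equation}\label{level-sets}
|T_t\cap B|\leq2\delta|T_t|+\lambda^{2-\eta/2}.
\end{equation}
\item Some $g_1\neq0$, supported on at most $\sqrt N$ points, satisfies $\|\Pi_Bg_1\|_2^2\geq\theta\|g_1\|_2^2$.
\end{enumerate}
\end{lemma}

The second lemma approximates the gradient of the $L_4$-norm on $F$ by a member of $\mathcal P_\lambda$. It is a form of Maurey's empirical method \cite{pisier}.

\begin{lemma}\label{predictor}
Let $F$ be $\ell$-sparse, and suppose that $\|\varphi\|_2\leq1$ and $\|\widehat\varphi\|_1\leq\lambda$. Then there is a $\Phi\in\mathcal P_\lambda$ such that $\Pi_F(|\varphi|^2\varphi-\Phi)=u+u'$, where
\begin{equation}
\|\widehat u\|_1\leq C_\ell\big(\|\widehat\varphi\|_1+\sqrt\lambda\big),\qquad\|u'\|_2\leq C_\ell\lambda^{-\eta/2}\big(1+\|\varphi\|_4^2\big).
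\end{equation}
\end{lemma}

We first deduce the proposition, by a dense model argument in the spirit of Conlon and Gowers \cite{cg}.

\begin{proof}[Proof of Proposition \ref{base}]
Let $U$ be the support of $g_1$ and let $g=\Pi_Bg_1/\|\Pi_Bg_1\|_2$. Then
\begin{equation}
\int_U|g|^2\geq\frac{|\langle g,g_1\rangle|^2}{\|g_1\|_2^2}\geq\theta.
\end{equation}
To bound $\kappa_2(B)$, let $f\in\mathcal T_B$ with $\|f\|_2=1$. It suffices to find a function $\varphi$ with
\begin{equation}\label{goal}
\|f-\varphi\|_2\leq1/2,\qquad\|\varphi\|_4\leq C,
\end{equation}
since then $1/2\leq\re\langle f,\varphi\rangle\leq C\|f\|_{4/3}\leq C\|f\|_1^{1/2}$.

For $j\geq1$, let $S_j=\{\gamma:2^{-j}<|\widehat f(\gamma)|\leq2^{1-j}\}$ and $f_j=\Pi_{S_j}f$, so that $\sum_j4^{-j}|S_j|\leq1$. Put $\lambda_j=2^{j+3}$ and $\nu_j=\lambda_j^{2-\eta/2}$. Fix an absolute $j_0$ with $\lambda_{j_0}\geq\lambda_0$ and $\sum_{j>j_0}2^{1-j}\sqrt{\nu_j}\leq1/4$. Let $\mathcal D_j$ be the compact convex set of functions $d'+d''$, where $d',d''\in\mathcal T_F$ satisfy
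\begin{equation}
\|\widehat{d'}\|_\infty\leq2\delta\cdot2^{1-j},\quad\|\widehat{d'}\|_1\leq2^{1-j}|S_j|,\qquad\|\widehat{d''}\|_\infty\leq2^{1-j},\quad\|\widehat{d''}\|_1\leq2^{1-j}\nu_j.
\end{equation}
Set $\varphi_{j_0}=\sum_{j\leq j_0}f_j$. For $j>j_0$, set $\varphi_j=\varphi_{j-1}+f_j-d_j$, where $d_j\in\mathcal D_j$ minimizes $\|\varphi_j\|_4$. We stop at an index beyond the last non-empty $S_j$ and call the result $\varphi$.

Every partial sum of the $d_j''$ has $L_2$-norm at most $1/4$. So does every partial sum of the $d_j'$, because
\begin{equation}
\Big\|\sum_jd_j'\Big\|_2^2\leq2\sum_{i\leq j}\|\widehat{d_i'}\|_1\|\widehat{d_j'}\|_\infty\leq32\delta\sum_i4^{-i}|S_i|\leq\frac1{16}.
\end{equation}
This proves the first part of \eqref{goal}, and it shows that $\|\varphi_j\|_2\leq2$. Moreover, $\|\widehat{d_j}\|_1\leq2^{1-j}(|S_j|+\nu_j)$ and $\nu_j\leq4^j$ for $j>j_0$. Hence
\begin{equation}\label{l1}
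\|\widehat{\varphi_j}\|_1\leq12\cdot2^j,\qquad\sum_j2^{-j}\|\widehat{\varphi_j}\|_1\leq4\sum_i4^{-i}(2|S_i|+\nu_i)\leq C.
\end{equation}

Fix $j>j_0$, and let $\Phi$ be given by Lemma \ref{predictor} for $\varphi_j/2$ and $\lambda_j$. Since $S_j\subset B$, the bound \eqref{level-sets} gives
\begin{equation}
|\langle f_j,\Phi\rangle|\leq2^{1-j}\int_0^\infty|S_j\cap T_t|\,dt\leq2^{1-j}\int_0^\infty\big(\min\{|S_j|,2\delta|T_t|\}+\min\{\nu_j,|T_t|\}\big)\,dt.
\end{equation}
The right side equals $\max_{d\in\mathcal D_j}\re\langle d,\Phi\rangle$, as we see by placing $d'$ and $d''$ on the largest coefficients of $\Phi$ in $F$. So some $d\in\mathcal D_j$ satisfies $\re\langle f_j-d,\Phi\rangle\leq0$. Note that $f_j-d$ has spectrum in $F$, has $L_2$-norm at most $C$, and has Fourier coefficients bounded by $C2^{-j}$. Using convexity, then the minimality of $d_j$, and then Lemma \ref{predictor}, we obtain
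\begin{equation}
\begin{split}
\|\varphi_j\|_4^4-\|\varphi_{j-1}\|_4^4&\leq4\re\langle f_j-d_j,|\varphi_j|^2\varphi_j\rangle\leq4\re\langle f_j-d,|\varphi_j|^2\varphi_j\rangle\\
&\leq C2^{-j}\big(\|\widehat{\varphi_j}\|_1+2^{j/2}\big)+C2^{-j\eta/2}\big(1+\|\varphi_j\|_4^2\big).
\end{split}
\end{equation}
We sum over $j$, using \eqref{l1} and $\|\varphi_{j_0}\|_\infty\leq C$. This shows that $X=\max_j\|\varphi_j\|_4^4$ satisfies $X\leq C+C\sqrt X$. Thus $X\leq C$, which proves \eqref{goal}.
\end{proof}

We finish by proving the two lemmas.

\begin{proof}[Proof of Lemma \ref{random-set}]
Let $c>0$ be a small absolute constant, and let $l_0=\lfloor(\log N)^{1/5}\rfloor$. For $1\leq l\leq l_0$, take a layer $I_l$ of $m_l=\lceil c4^ll^{-3}\log N\rceil$ indices, and put $b_i=2^{-l}$ for $i\in I_l$. Choose $t_i\in\Sigma$ and $z_i\in\T$ independently and uniformly. We define $g_0$ through the Riesz product
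\begin{equation}\label{riesz}
\widehat{g_0}(\gamma):=\frac1{\sqrt N}\prod_i\frac{1+b_iz_i\gamma(t_i)}{\sqrt{1+b_i^2}},
\end{equation}
and we set
\begin{equation}
F:=\Big\{\gamma:~\sum_{i\in I_l}\re z_i\gamma(t_i)\geq2^{-l-1}m_l~\text{ for all }l\leq l_0\Big\}.
\end{equation}

We first show that $F$ carries almost all of the mass of $g_0$. We have $N|\widehat{g_0}(\gamma)|^2=\prod_i(1+\beta_i\re z_i\gamma(t_i))$, where $\beta_i=2b_i/(1+b_i^2)$. These products have mean $1$ and are uncorrelated for distinct $\gamma$. Their second moments are $\prod_i(1+\beta_i^2/2)\leq CN^{Cc}$. Hence $\|g_0\|_2\to1$ in probability when $c$ is small.

If we weight the probability space by $N|\widehat{g_0}(\gamma)|^2$, the variables $\re z_i\gamma(t_i)$ remain independent and have means $\beta_i/2\geq4b_i/5$. Chebyshev's inequality then gives
\begin{equation}
\E\|g_0-\Pi_Fg_0\|_2^2\leq\sum_{l\leq l_0}\frac{12\cdot4^l}{m_l}=o(1).
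\end{equation}

Next, expand \eqref{riesz} over subsets $S$ of the indices. This writes $g_0$ as a sum of $L_2$-normalized point masses with coefficients $c_S\prod_{i\in S}z_i$. Here $c_S^2$ is the law of a random set which contains each $i$ independently with probability $b_i^2/(1+b_i^2)$. Its Shannon entropy is at most $C\sum_lm_ll4^{-l}\leq Cc\log N+C$.

Let $g_1$ be the sum of the terms with $c_S^2\geq N^{-1/2}$. It is supported on at most $\sqrt N$ points. By the orthogonality of the phases and Markov's inequality, $\E\|g_0-g_1\|_2^2\leq Cc+o(1)$. We now fix $c$ so small that, with probability at least $1/2$,
\begin{equation}\label{mass}
\|\Pi_Fg_1\|_2\geq\|g_1\|_2/2>0.
\end{equation}

We turn to the sparseness of $F$. Let $S\subset\widehat\Sigma$ have $v$ elements, where $2\leq v\leq2^{l_0}$, and put $l=\lceil\log_2v\rceil$ and $b=2^{-l}$. The independent variables $\xi_i=\re z_i\sum_{\gamma\in S}\gamma(t_i)$ have mean $0$ and variance $v/2$, and they satisfy $b|\xi_i|\leq1$. Hence $\E e^{b\xi_i/2}\leq e^{b^2v/8}$. If $S\subset F$, then $\sum_{i\in I_l}\xi_i\geq vbm_l/2$. Therefore
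\begin{equation}\label{small-sets}
\mathbb P(S\subset F)\leq e^{-vb^2m_l/8}\leq N^{-cv/(8\log_2^3(2v))}.
\end{equation}

Fix an absolute $t$ for which the right side of \eqref{small-sets} at $v=t^2$ is at most $N^{-2t-1}$. With probability $1-o(1)$, the set $F$ contains no $X+Y$ with $|X|=|Y|=t$ and all $t^2$ sums distinct. Any two sets of size $t^3$ have such subsets: take any $t$ elements of the first, and choose elements of the second greedily. Thus $F$ is $\ell$-sparse with $\ell=t^3$.

It remains to choose $B$ and verify \eqref{level-sets}. Suppose first that $\lambda_0\leq\lambda\leq(\log N)^{3/\eta}$, and let $v=\lceil\lambda^{2-\eta/2}\rceil\leq2^{l_0}$. By \eqref{small-sets}, the probability that $F$ contains $v$ frequencies of some $\Phi\in\mathcal P_\lambda$ is at most
\begin{equation}
(5N)^{3Q}Q^{3v}N^{-cv/(8\log_2^3(2v))}\leq1/N,
\end{equation}
provided that $\lambda_0$ is a large absolute constant and $N$ is large. So with probability $1-o(1)$, for all dyadic $\lambda$ in this range, \eqref{level-sets} holds for every $B\subset F$. We fix an $\ell$-sparse realization of $F$ which has this property and satisfies \eqref{mass}.

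Now color the elements of $F$ independently and uniformly with $1/\delta$ colors. By Chernoff's bound, a given color class violates \eqref{level-sets} for a given set $T_t$ with probability at most $\exp(-\lambda^{2-\eta/2})$. For each $\lambda$ there are at most $N(5N)^{3Q}$ non-empty sets $T_t$. The total failure probability over all dyadic $\lambda>(\log N)^{3/\eta}$ is therefore $o(1)$. Fix a coloring in which no class fails. By \eqref{mass}, one class $B$ satisfies $\|\Pi_Bg_1\|_2^2\geq(\delta/4)\|g_1\|_2^2=\theta\|g_1\|_2^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{predictor}]
Constants in this proof may depend on $\ell$. Let $\mu(\gamma)=(|\widehat\varphi(\gamma)|+|\widehat\varphi(-\gamma)|)/\lambda$, so that $\|\mu\|_1\leq2$ and $\|\mu\|_\infty\leq2/\lambda$. Let $W$ consist of the $\lceil\lambda^{4\eta}\rceil$ frequencies $w$ with the largest values of $\mu(F-w)$, or of all frequencies if there are fewer than this.

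Since $F$ is $\ell$-sparse, at most $\ell|W|^\ell$ frequencies lie in $\ell$ or more of the sets $F-w$ with $w\in W$. As $|W|^{\ell+1}\leq C\sqrt\lambda$, it follows that
\begin{equation}\label{popular}
\sum_{w\in W}\mu(F-w)\leq\ell\|\mu\|_1+\ell|W|^{\ell+1}\|\mu\|_\infty\leq\frac C\lambda\big(\|\widehat\varphi\|_1+\sqrt\lambda\big).
\end{equation}
In particular, $\mu(F-w)\leq C\lambda^{-4\eta}$ for $w\notin W$.

Write $\widehat\varphi(\gamma)=\sum_\zeta\zeta v_{\gamma,\zeta}$, where $\zeta\in\{\pm1,\pm i\}$, $v_{\gamma,\zeta}\geq0$ and $\sum_\zeta v_{\gamma,\zeta}\leq2|\widehat\varphi(\gamma)|$. Consider the random function which equals $2\lambda\zeta\gamma$ with probability $v_{\gamma,\zeta}/(2\lambda)$, and is $0$ otherwise. Its mean is $\varphi$. Let $Y_1,Y_2,Y_3$ be independent averages of $Q$ independent copies of it, and let $\Phi=Y_1Y_2\overline{Y_3}$. Then $\Phi-|\varphi|^2\varphi=\sum_{i=1}^3Z_i\Psi_i$, where
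\begin{equation}
(Z_1,Z_2,Z_3)=(Y_1-\varphi,~Y_2-\varphi,~\overline{Y_3-\varphi}),\qquad(\Psi_1,\Psi_2,\Psi_3)=(|\varphi|^2,~Y_1\overline\varphi,~Y_1Y_2).
\end{equation}
Each $Z_i$ is independent of $\Psi_i$. For any scalars $c_\gamma$ we have
\begin{equation}\label{variance}
\E|\widehat{Z_i}(\gamma)|\leq3\lambda\mu(\gamma),\qquad\E\Big|\sum_\gamma c_\gamma\widehat{Z_i}(\gamma)\Big|^2\leq4\lambda^\eta\sum_\gamma\mu(\gamma)|c_\gamma|^2.
\end{equation}
Hence $\E|Y_i(x)|^2\leq|\varphi(x)|^2+8\lambda^\eta$, and $\E|\widehat{Y_i\psi}(w)|^2\leq|\widehat{\varphi\psi}(w)|^2+8\lambda^{\eta-1}\|\psi\|_2^2$ for every fixed function $\psi$. Applying these bounds once for $\Psi_2$ and twice for $\Psi_3$ gives
\begin{equation}\label{psi}
\E\|\Psi_i\|_2^2\leq C\lambda^{2\eta}\big(1+\|\varphi\|_4^4\big),\qquad\E|\widehat{\Psi_i}(w)|^2\leq C\quad\text{for all $w$}.
\end{equation}

Set $u=-\Pi_F\sum_iZ_i\Pi_W\Psi_i$ and $u'=-\Pi_F\sum_iZ_i\Pi_{W^c}\Psi_i$. By \eqref{popular}, \eqref{variance} and \eqref{psi},
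\begin{equation}
\begin{split}
\E\|\widehat u\|_1&\leq C\lambda\sum_{w\in W}\mu(F-w)\leq C\big(\|\widehat\varphi\|_1+\sqrt\lambda\big),\\
\E\|u'\|_2^2&\leq C\lambda^\eta\sum_i\sum_{w\notin W}\mu(F-w)\,\E|\widehat{\Psi_i}(w)|^2\leq C\lambda^{-\eta}\big(1+\|\varphi\|_4^4\big).
\end{split}
\end{equation}
By Markov's inequality, some realization satisfies both bounds with the constants tripled.
\end{proof}

\section{Conclusion}\label{conclusion}
We have shown that a set of integers can be $\Lambda(p)$ for all $p<2$ without being $\Lambda(2)$. The mechanism is a jump in entropy at $p=2$. For $h\in\mathcal T_B$, the density proportional to $|h|^p$ has bounded entropy when $p<2$, but it can have entropy of order $\log N$ when $p=2$. After taking a power of $B$ and passing to a coset, the first property survives by Theorem \ref{entropy}, while the second turns into concentration.

Our method only produces the critical exponent $2$. It does not decide whether, for each $0<q<2$, there is a set which is $\Lambda(p)$ exactly when $p<q$. It would also be interesting to prove Theorem \ref{entropy} without the inverse theorem, and with a reasonable bound on $D$.

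\end{document}
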